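\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\makeatletter
\renewcommand{\subsubsection}{\@startsection{subsubsection}{3}{0mm}{1.5ex}{-0.5em}{\normalfont\itshape}}
\makeatother
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{ddd}[prop]{Definition}
\newcommand{\proof}{\noindent{\it Proof.}\ }
\newcommand{\hB}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\naaa}{\mathfrak n}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
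\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\mathrm{id}}

\title{Scattering theory and the Plancherel theorem\\ for geometrically finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction and statement of the results}

\subsection{Introduction}

\subsubsection{}
One expects the continuous spectrum of a non-compact locally symmetric space to be carried by Eisenstein series. These are sums over the fundamental group, and in general they converge only for parameters far from the spectrum. So there are two problems. The first is to continue the series meromorphically. The second is to show that their values on the unitary axis account for the whole continuous spectrum. This paper solves both problems for all geometrically finite spaces of rank one.

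\subsubsection{}
For lattices the solution is due to Selberg and Langlands \cite{La}. For convex cocompact groups it is due to Bunke and Olbrich \cite{BO00}, apart from groups with large critical exponent acting on the Cayley plane $H\mathbb O^2$.

The closest earlier work is their paper \cite{BO}. It continues the Eisenstein series and the scattering matrix of a geometrically finite group under three hypotheses. The symmetric space must not be $H\mathbb O^2$. The cusps must be regular, which can fail in quaternionic hyperbolic space. The twist must be admissible, which fails for most unitary twists. The spectral decomposition is left open in \cite{BO}, and it is listed as unknown in \cite{Be}.

\subsubsection{}
More is known for the Laplacian on functions. On real hyperbolic manifolds Lax and Phillips \cite{LP} obtained the spectral resolution, and Guillarmou and Mazzeo \cite{GM} continued the resolvent and the Poincar\'e series. Li \cite{Li} proved finiteness of the small eigenvalues in rank one. On surfaces, unitary twists are treated in \cite{DFP}, and twists which are unitary at the cusps in \cite{DM}. For the larger class of non-expanding twists Fedosova and Pohl \cite{FP} proved convergence of the Eisenstein series of Fuchsian groups. Without cusps, Poincar\'e series have been continued for all Anosov groups \cite{BLW}.

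\subsubsection{}
We remove all three hypotheses of \cite{BO}. The only remaining condition is that the twist be non-expanding, and without it the series do not converge. In the same generality we continue the resolvent on every locally homogeneous bundle. For unitary twists we then prove the Plancherel theorem.

We do not obtain estimates which are uniform in the bundle. In particular the strong spectral gap of \cite{KKS} is not a consequence of our results.

\subsubsection{}
The framework of push-down, extension and restriction is that of \cite{BO00,BO}. Their embedding and twisting arguments are replaced by a transfer operator, built from a smooth partition of unity near the limit set. Two classical ideas enter. Such operators have small essential spectrum on $C^k$ for large $k$ (Ruelle \cite{Ru}), and a parabolic fixed point can be handled by subtracting a Taylor polynomial (Mayer \cite{Ma}). We let the operator act on the compactified symmetric space as well as on its boundary. This gives the resolvent, with enough control in the cusps to evaluate Stone's formula.

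\subsection{Groups and cusps}

\subsubsection{}
Let $G=NAK$ be a connected linear simple Lie group of real rank one. Put $M=Z_K(A)$ and $P=MAN$. Let $w\in K$ represent the non-trivial Weyl element, and put $\bar N=wNw^{-1}$. We write $X=G/K$, $o=eK$, $\partial X=G/P$, $\infty=eP$ and $\bar X=X\cup\partial X$. The smooth structure of $\bar X$ is described in \ref{chart}.

Let $\naaa=\naaa_1\oplus\naaa_2$ be the decomposition into the root spaces of $\alpha$ and $2\alpha$. We identify $\alpha$ with $1\in\C$, so that $2\rho=\dim\naaa_1+2\dim\naaa_2$. Define $a_y\in A$ by $a_y^\alpha=y$. The metric is normalized by $\dist(o,a_yo)=|\log y|$, and $|g|:=\dist(o,go)$. We give $K$ mass one and normalize $dn$ such that the integral of a density $f$ on $\partial X$ is $\int_Kf(k)\,dk=\int_Nf(nw)\,dn$. On $X=NAo$ we use $dx=y^{-2\rho-1}dn\,dy$, and $dg=dx\,dk$.

\subsubsection{}\label{geom}
Let $\Gamma\subset G$ be discrete, torsion-free and geometrically finite, with limit set $\Lambda$. Put $\Omega=\partial X\setminus\Lambda$, $Y=\Gamma\backslash X$ and $B=\Gamma\backslash\Omega$. Let $\Pi\subset\Lambda$ be the set of parabolic points, and let $U_p\subset\Gamma$ be the stabilizer of $p\in\Pi$. We use the following consequences of geometrical finiteness \cite{Bow}.
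\begin{enumerate}
\item Every $x\in\Lambda\setminus\Pi$ is conical: there are $g_n\in\Gamma$ such that $g_no$ and $g_nx$ converge to different points of $\partial X$.
\item $\Gamma\backslash\Pi$ is finite, and $U_p$ is conjugate to a subgroup of $MN$.
\item There is a locally finite family of disjoint cusp regions $C_p\subset\bar X\setminus\Lambda$, $p\in\Pi$, with $gC_p=C_{gp}$. The set $C_p$ is closed in $\bar X\setminus\{p\}$, and its complement there is relatively compact modulo $U_p$. The complement of $\bigcup_pC_p$ in $\bar X\setminus\Lambda$ is relatively compact modulo $\Gamma$.
\end{enumerate}

\subsubsection{}
Fix smooth functions $\chi_p:\bar X\setminus\{p\}\to[0,1]$ with $g\chi_p=\chi_{gp}$, such that $\chi_p$ is supported in the interior of $C_p$ and $1-\chi_p$ has compact support modulo $U_p$. Choose $0\le\eta_p\in C_c^\infty(\bar X\setminus\{p\})$ and $\chi_0\in C_c^\infty(\Omega)$ with
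$$\sum_{u\in U_p}u\eta_p=1-\chi_p\ ,\qquad \sum_{g\in\Gamma}g\chi_0=1-\sum_{p\in\Pi}\chi_p\quad\mbox{on }\Omega\ .$$
The cusp $p$ has full rank if $U_p\backslash(\partial X\setminus\{p\})$ is compact. Let $\cP^{max}$ be a set of representatives of the cusps of full rank. For $p\in\cP^{max}$ we fix $k_p\in K$ with $k_p\infty=p$ and use it to view $U_p$ as a subgroup of $MN$. It acts on $N=MN/M$, and we put $\vol_p=\vol(U_p\backslash N)$.

\subsection{Twists and bundles}

\subsubsection{}
A twist is a finite-dimensional representation $(\vp,V_\vp)$ of $\Gamma$. The following notion is the one used for Fuchsian groups in \cite{FP}.

\begin{ddd}
The twist $\vp$ is non-expanding if the eigenvalues of $\vp(u)$ have modulus one for all $u\in U_p$ and $p\in\Pi$.
\end{ddd}

Unitary twists are non-expanding, and so are the admissible twists of \cite{BO}. For $u\in U_p$ we have $|u^n|=O(\log|n|)$ as $|n|\to\infty$. So if the condition fails, then $\|\vp(g)\|e^{-s|g|}$ is unbounded on $\Gamma$ for every $s$, and there is no half-plane of convergence. From now on $\vp$ is non-expanding. The dual twist $\tilde\vp$ is then non-expanding, too.

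\subsubsection{}
Let $\sigma$ and $\gamma$ be finite-dimensional unitary representations of $M$ and $K$. Sections of $V(\sigma_\lambda,\vp)\to\partial X$ are functions $f:G\to V_\sigma\otimes V_\vp$ with $f(gman)=a^{\lambda-\rho}\sigma(m)^{-1}f(g)$. Sections of $V(\gamma,\vp)\to X$ are functions $F:G\to V_\gamma\otimes V_\vp$ with $F(gk)=\gamma(k)^{-1}F(g)$. In both cases $\Gamma$ acts by $gf=\vp(g)f(g^{-1}\,\cdot\,)$, and the quotient bundles over $B$ and $Y$ are denoted by $V_B$ and $V_Y$. We write $\gamma_\lambda$ for $(\gamma_{|M})_\lambda$. Distribution sections of $V(\sigma_\lambda,\vp)$ are functionals on $C^\infty(\partial X,V(\tilde\sigma_{-\lambda},\tilde\vp))$.

Restriction to $K$ identifies the spaces for different $\lambda\in\C$, so we can speak of meromorphic families of vectors and of continuous maps. A family of maps is \emph{finitely meromorphic} if all its singular Laurent coefficients have finite rank. This property is preserved by composition and transposition.

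\subsubsection{}
For $T\in\Hom_M(V_\sigma,V_\gamma)$ the Poisson transform is $P^T_\lambda v(g)=\int_K\gamma(k)Tv(gk)\,dk$. Let $\Delta$ be minus the Casimir operator, normalized to be of Laplace type on $X$. If $\sigma$ is irreducible, then $\Delta P^T_\lambda=(c_\sigma-\lambda^2)P^T_\lambda$ with $c_\sigma\in\R$.

The Knapp--Stein operator is the continuation of $\hat J_\lambda f(g)=\int_Nf(gnw)\,dn$. For irreducible $\sigma$ and real $t\ne0$ we have $\hat J_{it}^*\hat J_{it}=\mu_\sigma(t)^{-1}\id$. Here $\mu_\sigma$ is Harish-Chandra's Plancherel density; it is even, and it does not change if $\sigma$ is replaced by its dual or its Weyl conjugate. The unitary representations $H^{\sigma,it}=L^2(\partial X,V(\sigma_{it}))$, $\sigma\in\hat M$, $t>0$, are irreducible and pairwise inequivalent. See \cite{Kn} for these facts.

\subsection{The main results}

\subsubsection{}
The push-down is the sum $\pi^\Gamma_*f=\sum_{g\in\Gamma}gf$, taken outside the limit set. The operators $\pi^{U_p}_*$ are defined in the same way, and they are continued in Proposition \ref{pure}. Their transposes $ext^{U_p}$ act on distributions with compact support in $\partial X\setminus\{p\}$.

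\begin{ddd}
Let $D_\Gamma(\sigma_\lambda,\vp)$ be the space of all $d=(\phi,(v_p)_{p\in\Pi})$, where $\phi$ is a $\Gamma$-invariant distribution section of $V(\sigma_\lambda,\vp)$ on $\Omega$, and the $v_p$ are distribution sections on $\partial X$ such that $gv_p=v_{gp}$ and $v_p=\chi_p\phi$ on $\partial X\setminus\{p\}$. For such $d$, and for $v\in{}^\Gamma C^{-\infty}(\partial X,V(\sigma_\lambda,\vp))$, put
\begin{align}
ext^\Gamma(d)&=\sum_{g\in\Gamma}g(\chi_0\phi)+\sum_{p\in\Pi}v_p\ ,\label{extsum}\\
res^\Gamma(v)&=\big(v_{|\Omega},(res_pv)_{p\in\Pi}\big)\ ,\qquad res_pv=v-ext^{U_p}(\eta_pv)\ .\nonumber
\end{align}
\end{ddd}

In \cite{BO} the distributions $v_p$ are parametrized by asymptotic terms at the cusp. The description above needs no such terms. The case $\phi=0$, $\supp v_p\subset\{p\}$ contains the classical Eisenstein series of a cusp.

\begin{theorem}\label{A}
Let $G$ be any group of rank one as above, $\Gamma$ geometrically finite, and $\vp$ non-expanding.
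\begin{enumerate}
\item The series (\ref{extsum}) converges weakly for large $\Ree\lambda$. There it is the restriction of a finitely meromorphic family on $\C$ of continuous maps, defined on the space of all tuples $(\phi,(v_p))$ of distributions and again denoted by $ext^\Gamma$. Hence the Eisenstein series $P^T_\lambda\circ ext^\Gamma$ is finitely meromorphic on $\C$.
\item For $\lambda$ outside a countable set,
$$ext^\Gamma:D_\Gamma(\sigma_\lambda,\vp)\longrightarrow{}^\Gamma C^{-\infty}(\partial X,V(\sigma_\lambda,\vp))$$
is an isomorphism with inverse $res^\Gamma$.
\item Let $\sigma$ be Weyl invariant, and let $J_\lambda$ be the normalized Knapp--Stein operator, so that $J_{-\lambda}J_\lambda=\id$. The scattering matrix $S^\Gamma_\lambda=res^\Gamma\circ J_\lambda\circ ext^\Gamma$ is meromorphic on $\C$. On $D_\Gamma(\sigma_\lambda,\vp)$ it satisfies, outside a countable set,
$$S^\Gamma_{-\lambda}\circ S^\Gamma_\lambda=\id\ ,\qquad ext^\Gamma\circ S^\Gamma_\lambda=J_\lambda\circ ext^\Gamma\ .$$
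\end{enumerate}
\end{theorem}

Lemma \ref{deform} shows that the isomorphism in 2.\ is determined by the series (\ref{extsum}).

\subsubsection{}
Let $c_1,\dots,c_m$ be the distinct values of $c_\sigma$ for $\sigma\subset\gamma_{|M}$. Let $\Sigma$ be the Riemann surface of the functions $\lambda_j=\sqrt{c_j-z}$. On its physical sheet all $\lambda_j$ have positive real part. Let $R_X(z)=(\Delta-z)^{-1}$ on $V(\gamma)$. For $z\ll0$ define $R_Y(z)$ by $R_Y(z)\pi^\Gamma_*f=\pi^\Gamma_*R_X(z)f$, where $f\in C_c^\infty(X,V(\gamma,\vp))$. If $\vp$ is unitary, this is the resolvent of $\Delta$ on $L^2(Y,V_Y(\gamma,\vp))$.

\begin{theorem}\label{B}
The family $R_Y(z):C_c^\infty(Y,V_Y(\gamma,\vp))\to C^\infty(Y,V_Y(\gamma,\vp))$ continues meromorphically to $\Sigma$. It is finitely meromorphic wherever $R_X(z)$ is, and in particular everywhere if $\gamma$ is trivial. The Poincar\'e series $\sum_{g\in\Gamma}\vp(g)e^{-s\dist(x,gx')}$ continues meromorphically to $s\in\C$.
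\end{theorem}

\subsubsection{}
Now let $\vp$ be unitary. For $p\in\cP^{max}$ the group $U_p\subset MN$ acts on $V_\sigma\otimes V_\vp$, where $N$ acts trivially on $V_\sigma$. Let $\pr_p$ be the orthogonal projection onto the invariants. Put
$$\pi^\Gamma_{*,p}f=\pr_p\sum_{g\in U_p\backslash\Gamma}(gf)(k_p)\ .$$
Both $\pi_*^\Gamma$ and $\pi^\Gamma_{*,p}$ continue meromorphically (Proposition \ref{push} and \ref{cuspcomp}). For $\sigma\in\hat M$ and $t>0$ define the Hilbert space
$$\cB(\sigma_{it},\vp)=L^2(B,V_B(\sigma_{it},\vp))\oplus\bigoplus_{p\in\cP^{max}}(V_\sigma\otimes V_\vp)^{U_p}\ ,$$
$$\|(\phi,\xi)\|^2=\mu_\sigma(t)^{-1}\|\phi\|^2_{L^2(B)}+\sum_p\vol_p|\xi_p|^2\ .$$
For $t$ outside a discrete set we define the extension of $d=(\phi,\xi)$ by
\begin{equation}\label{adj}
(f,ext^\Gamma d)=(\pi^\Gamma_*f,\phi)_{L^2(B)}+\sum_p(\pi^\Gamma_{*,p}f,\xi_p)\ ,\qquad f\in C^\infty(\partial X,V(\sigma_{it},\vp))\ .
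\end{equation}
This makes sense by Proposition \ref{norm}. If $\phi$ has compact support, it is a value of the continuation in Theorem \ref{A}. For a smooth vector $f\in H^{\tilde\sigma,-it}$ we obtain the Eisenstein series $E(d,f)(g)=\langle ext^\Gamma d,gf\rangle\in V_\vp$. Let $L^2_{disc}$ be the closed span of the irreducible subrepresentations of $L^2(\Gamma\backslash G,\vp)$.

\begin{theorem}\label{C}
For $F\in C_c^\infty(\Gamma\backslash G,\vp)$ put $\cF F(\sigma,t)=\sum_{d,f}(F,E(d,f))\,d\otimes f$, where $d$ and $f$ run through orthonormal bases and the $f$ are $K$-finite. Then $\cF$ extends to a bounded operator which vanishes on $L^2_{disc}$ and induces a unitary equivalence of representations of $G$,
$$L^2(\Gamma\backslash G,\vp)\ominus L^2_{disc}\ \cong\ \bigoplus_{\sigma\in\hat M}\int^\oplus_{(0,\infty)}\cB(\sigma_{it},\vp)\,\hat\otimes\,H^{\tilde\sigma,-it}\ \frac{\dim\sigma}{2\pi}\,dt\ .$$
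In particular, $\Delta$ has no singular continuous spectrum on any of the bundles $V_Y(\gamma,\vp)$.
\end{theorem}

Thus a cusp of smaller rank contributes to the continuous spectrum only through the corresponding end of $B$.

\begin{theorem}\label{D}
Let $\vp$ be unitary.
\begin{enumerate}
\item On each bundle $V_Y(\gamma,\vp)$ the eigenvalues of $\Delta$ have no finite accumulation point. Every irreducible representation which is not in the discrete series of $G$ has finite multiplicity in $L^2_{disc}$.
\item Assume that $\Omega\ne\emptyset$. Then $\Delta$ has only finitely many eigenvalues on each bundle. No $H^{\sigma,it}$ with $t\neq0$ occurs in $L^2_{disc}$. Every discrete series representation occurs with infinite multiplicity.
\end{enumerate}
\end{theorem}

\section{Analysis on the symmetric space}

\subsection{The compactification}

\subsubsection{}\label{chart}
We use the coordinates $(n,y,k)\mapsto na_yk$ on $G$. In these coordinates $a_r$ acts by the dilation $\delta_r(n,y)=(a_rna_r^{-1},ry)$ and fixes $k$. The next lemma recalls the construction of Oshima \cite{Os}.

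\begin{lem}
Left translation by $g$ extends smoothly, jointly in $g$, to all points $(n,0,k)$ with $gnwP\ne\infty$. It multiplies $y$ by a positive smooth function.
\end{lem}
\proof
By assumption $gn=n'ma_t\bar n\in NMA\bar N$, with smooth dependence on $(g,n)$. The element $a_y^{-1}\bar na_y$ is polynomial in $y$ and equals $1$ at $y=0$. Write it as $n''a_\tau k'$. Then
$$gna_yk=n'\,(ma_{ty}n''a_{ty}^{-1}m^{-1})\cdot a_{t\tau y}\cdot mk'k\ ,$$
and all three factors have coordinates which are smooth up to $y=0$. \hB

The translates of $N\times[0,\infty)\times K$ therefore form an atlas of a principal $K$-bundle over $\bar X$ on which $G$ acts smoothly. The point $(n,0)$ is $nwP$. So $V(\gamma)$ extends to an equivariant Hermitian bundle over $\bar X$. Since $ka_{1/\tau}=kwa_\tau w^{-1}$, polar coordinates extend to a diffeomorphism $K/M\times[0,1)\to\bar X\setminus\{o\}$, and their lift $ka_{1/\tau}$ is smooth up to $\tau=0$.

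\subsubsection{}
Fix a $K$-invariant boundary defining function $\varrho$ which equals $e^{-\dist(o,\cdot)}$ outside a ball. Throughout we write $s=\rho+\lambda$, and we put
$$\cC_\lambda=\varrho^s\,C^\infty(\bar X,V(\gamma,\vp))\ .$$
We identify $F=\varrho^sh$ with $h$. The action of $g$ then becomes $h\mapsto j_g^s\,gh$, where $j_g=(\varrho\circ g^{-1})/\varrho$ is smooth and positive on $\bar X$. This action is entire in $\lambda$. The boundary value $bF(g)=\lim_{y\to\infty}y^sF(ga_y)$ is an equivariant map from $\cC_\lambda$ onto $C^\infty(\partial X,V(\gamma_{-\lambda},\vp))$. In terms of $h$ it is the restriction to $\partial X$.

\subsubsection{}
In the chart $w(N\times[0,\infty)\times K)$ around $\infty$ the element $a_r$ acts by $\delta_{1/r}$. Hence for $\omega=(n,y)\ne(1,0)$ the point $\delta_r\omega$ is a smooth function of $(1/r,\omega)$ up to $1/r=0$, and $\varrho(\delta_r\omega)$ is $y/r$ times a positive smooth function. For $F=\varrho^sh$ we get
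\begin{equation}\label{symbol}
F(\delta_r\omega)=(ry)^s\,r^{-2s}\,\tilde h(1/r,\omega)\ ,
\end{equation}
where $\tilde h$ is smooth up to $1/r=0$ and entire in $\lambda$. The term obtained by putting $1/r=0$ in $\tilde h$ is the section $\Phi_\xi$, $\xi=bF(e)$, defined by $\Phi_\xi(\bar na_yk)=y^{-s}\gamma(k)^{-1}\xi$.

Let $r(n,y)\ge y$ be a norm which is homogeneous for the dilations. Let $\nabla_N$ be the gradient for a left $MN$-invariant metric on $N$. Left invariant vector fields lower the homogeneity by at least one. So for $y\ge1$
\begin{equation}\label{lead}
|F-\Phi_\xi|+|\nabla_NF|\le c\,y^{\Ree s}r^{-2\Ree s-1}\ .
\end{equation}
For $\Ree\lambda>0$ define $I(\lambda)\in\End_M(V_\gamma)$ by $I(\lambda)\xi=\int_N\Phi_\xi(n)\,dn$. Integrating (\ref{lead}) gives
\begin{equation}\label{Nint}
\int_NF(na_y)\,dn=y^{\rho-\lambda}I(\lambda)\,bF(e)+O(y^{\rho-\Ree\lambda-1})\ ,
\end{equation}
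uniformly for bounded $\lambda$ with $\Ree\lambda>0$. The operator $I(\lambda)$ is the Knapp--Stein integral on the $K$-type $\gamma$. It is therefore meromorphic on $\C$, and on the $\sigma$-isotypic part of $V_\gamma$
\begin{equation}\label{MS}
I(\pm it)^*I(\pm it)=\mu_\sigma(t)^{-1}\ .
\end{equation}

\subsection{Contraction}

\subsubsection{}
Fix a $K$-invariant metric on $\bar X$ and a $K$-invariant connection. Put $\|h\|_k=\sum_{i\le k}\sup|\nabla^ih|$, where $|\nabla^ih|$ is the norm of a multilinear map.

\begin{lem}\label{contr}
Let $C\subset\bar X$ be compact. Let $S\subset\Gamma$ be such that $So$ has no accumulation point in $C$. For $g\in S$ we have $j_g\asymp e^{-|g|}$ and $\|dg^{-1}\|\le ce^{-|g|}$ on $C$. For $x\in C$ and bounded $\lambda$,
\begin{multline*}
|\nabla^k(j_g^s\,gh)(x)|\le\|\vp(g)\|\,j_g(x)^{\Ree s}\Big(\|dg^{-1}_x\|^k\,|\nabla^kh(g^{-1}x)|\\
+c_k\sum_{i<k}e^{-i|g|}|\nabla^ih(g^{-1}x)|\Big)\ .
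\end{multline*}
\end{lem}
\proof
Write $g^{-1}=k_1a_tk_2$ with $t=e^{-|g|}$. For small $t$ the point $go$ is close to $k_2^{-1}\infty$. Hence $k_2C$ lies in a fixed compact subset of $N\times[0,\infty)$. There $a_t$ acts by $\delta_t$, and trivially on the fibres. All derivatives of $\delta_t$ of positive order are $O(t)$. Since $\varrho/y$ is smooth and positive, $\log(j_g/t)$ is bounded together with its derivatives. Now apply the chain rule and the Leibniz rule. \hB

\subsection{The resolvent of $X$}

\subsubsection{}
Let $\pr_j$ be the projection of $V_\gamma$ onto the sum of the $M$-types with $c_\sigma=c_j$. For $f\in C_c^\infty(X,V(\gamma))$ put
$$\hat f(\lambda)(g)=\int_0^\infty\!\!\int_Ny^{\lambda-\rho}f(gna_y)\,dn\,\frac{dy}y\ .$$
This is a smooth section of $V(\gamma_{-\lambda})$, and $f\mapsto\hat f(\lambda)$ is $G$-equivariant. For $f=\delta_o\xi$ we have $\hat f(\lambda)(k)=\gamma(k)^{-1}\xi$. By equivariance, $f\mapsto T^*\hat f(-it)$ is the adjoint of $P^T_{it}$.

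\begin{prop}\label{free}
We have $R_X(z)f=F_0+F_1+\dots+F_m$, where $F_0\in C_c^\infty(X,V(\gamma))$ and $F_j\in\cC_{\lambda_j}$ for $j\geq1$. The maps $f\mapsto F_j$ are meromorphic families on $\Sigma$, and
\begin{equation}\label{bF}
bF_j=\frac1{2\lambda_j}I(\lambda_j)^{-1}\pr_j\hat f(\lambda_j)\ .
\end{equation}
\end{prop}
\proof
Let $z\ll0$ and $G_z\xi=R_X(z)(\delta_o\xi)$. The function $\tau\mapsto G_z(a_{1/\tau})\in\End_M(V_\gamma)$ solves Harish-Chandra's radial equation on $(0,1)$ (see \cite{CM}). This equation has the form
$$\Big(-(\tau\partial_\tau-\rho)^2+\sum_jc_j\pr_j-z+\tau\,\mathcal R(\tau,\tau\partial_\tau)\Big)G_z=0\ ,$$
where $\mathcal R$ has order one and coefficients holomorphic for $|\tau|<1$. For generic $z$ the Frobenius solutions $\tau^{\rho\pm\lambda_j}(C_j+O(\tau))$, $C_j\in\End_M(\pr_jV_\gamma)$, span all solutions. Their power series parts are meromorphic in $\lambda_j\in\C$ and holomorphic for $|\tau|<1$. Since $G_z$ is square integrable at infinity, only the signs $+$ occur. Thus $G_z=\sum_jG_{z,j}$ outside $o$, where $G_{z,j}\xi$ belongs to $\cC_{\lambda_j}$ near $\partial X$ and $b(G_{z,j}\xi)(k)=C_j(z)\gamma(k)^{-1}\xi$.

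We determine $C_j(z)$. As $z\ll0$, the kernel $G_z$ is integrable. Its integral over $Na_y$ is the integrable fundamental solution of $-(y\partial_y-\rho)^2+\sum_jc_j\pr_j-z$. For $y>1$ it therefore equals $\sum_j(2\lambda_j)^{-1}y^{\rho-\lambda_j}\pr_j$. The $\lambda_j$ are distinct, and their differences tend to zero as $z\to-\infty$. Comparison with (\ref{Nint}) gives $I(\lambda_j)C_j(z)=(2\lambda_j)^{-1}\pr_j$. So every $G_{z,j}$ is meromorphic in $\lambda_j\in\C$.

Let $\beta\in C_c^\infty(X)$ equal one near $o$. We have $\beta G_z=(\Delta_{Dir}-z)^{-1}(\delta_o+[\Delta,\beta]G_z)$, where $\Delta_{Dir}$ is the Dirichlet realization on a large ball. Hence $\beta G_z$ is a meromorphic family of compactly supported distributions on $\Sigma$. Let $F_0$ and $F_j$ be the convolutions of $f$ with $\beta G_z$ and $(1-\beta)G_{z,j}$. Formula (\ref{bF}) follows by equivariance. \hB

\section{Pure cusps}

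\subsection{Structure of the stabilizer}

\subsubsection{}
In this section $U=U_p$. We are free to conjugate $U$ in $G$, so we assume that $p=\infty$.

\begin{lem}\label{struct}
After conjugation in $N$ there are a subalgebra $\naaa_U\subset\naaa$, an additive lattice $Z\subset\naaa_U$, a torus $M_U\subset M$ centralizing $\naaa_U$, and a homomorphism $Z\ni H\mapsto m_H\in M_U$ with the following properties. The elements $u_H=m_H\exp H$ form a subgroup of finite index in $U$. Moreover $\vp(u_H)=\sum_\vartheta\vartheta(H)p_\vartheta(H)$, a finite sum with unitary characters $\vartheta$ of $Z$ and matrix polynomials $p_\vartheta$.
\end{lem}
\proof
We use Auslander's theorem \cite{Au} in the form of \cite[Subsection 3.1]{BO}. After conjugation, a subgroup of finite index of $U$ is $\{m(v)v\mid v\in V\}$. Here $V$ is a lattice in a connected subgroup $\exp\naaa_U$ of $N$, and $m$ is a homomorphism to a torus centralizing this subgroup.

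Shrink $V$ until the Zariski closure of its image under $\vp$ is connected. This closure is nilpotent, hence the direct product of a torus and a unipotent group. The torus part of $\vp$ is a sum of characters of $V$, which are unitary since $\vp$ is non-expanding. The unipotent part extends to a homomorphism on $\exp\naaa_U$ by Malcev's theorem \cite[Ch.~II]{Ra}, so it is polynomial.

By \cite{Mo}, $V$ contains a subgroup of finite index of the form $\exp Z_0$, with $Z_0$ an additive lattice. Put $Z=2Z_0$. For $H,H'\in Z_0$ we have $\exp(2H)\exp(2H')=\exp(2H+2H')\exp([H,H'])^2$, and $\exp[H,H']$ is a commutator in $V$. Hence $\exp Z$ is a group, and every character of $V$ is additive on $Z$. \hB

\subsubsection{}
The subalgebra $\naaa_U$ need not be invariant under $A$; this is the case of a non-regular cusp. Let $W_1$ be its projection to $\naaa_1$, and let $W_2=\naaa_U\cap\naaa_2$. There is a linear map $\ell:W_1\to\naaa_2$ such that the elements of $\naaa_U$ are the sums $H=H_1+\ell H_1+H_2$ with $H_i\in W_i$. Define new dilations of $\naaa_U$ by $\delta'_r(H_1,H_2)=(rH_1,r^2H_2)$. Let $|H|$ be a homogeneous norm for them which is smooth outside $0$. Put $Q=\dim W_1+2\dim W_2$. Then $Q\le2\rho$, with equality exactly if the cusp has full rank.

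For $|H|=1$ and $x\in N\times[0,\infty)$ we have
\begin{equation}\label{tilt}
\exp(-\delta'_rH)\,x=\delta_r\omega\ ,\qquad\omega=\exp(-H_1-r^{-1}\ell H_1-H_2)\,\delta_{1/r}x\ .
\end{equation}
The point $\omega$ is smooth in $(1/r,H,x)$ and differs from $(1,0)$ at $1/r=0$. So the failure of regularity only affects terms of lower order. By (\ref{symbol}) we get $e^{|u_H|}\asymp(1+|H|)^2$. Hence, for $u\in U$ and $x$ in a compact subset of $\bar X\setminus\{p\}$,
\begin{equation}\label{growth}
\begin{gathered}
\dist_{\bar X}(u^{-1}x,p)=O(e^{-|u|/2})\ ,\qquad\|\vp(u)\|=O(e^{c|u|})\ ,\\
\#\{u\in U\mid |u|\le R\}=O(e^{QR/2})\ .
\end{gathered}
\end{equation}

\subsection{Push-down}

\subsubsection{}
The following lemma on sums of Epstein type is classical.

\begin{lem}\label{epstein}
Let $\vartheta$ be a unitary character of $Z$. Let $q$ be smooth on $\naaa_U\setminus\{0\}$ and invariant under the $\delta'_r$. Then $\sum_{0\ne H\in Z}\vartheta(H)q(H)|H|^{-\zeta}$ continues meromorphically to $\zeta\in\C$ as a continuous functional of $q$.
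\end{lem}
\proof
Choose $\beta\in C_c^\infty(0,\infty)$ with $\int\beta(t)\,dt/t=1$. Put $\psi_\zeta=q\,|\cdot|^{-\zeta}\beta(|\cdot|)\in C_c^\infty(\naaa_U)$. For large $\Ree\zeta$ and some $t_0>0$ the series equals
$$\int_{t_0}^\infty t^{-\zeta}\sum_{H\in Z}\vartheta(H)\psi_\zeta(\delta'_{1/t}H)\,\frac{dt}t\ .$$
By Poisson summation the inner sum is $c(\zeta)t^Q+O(t^{-\infty})$, where $c$ is entire and vanishes unless $\vartheta=1$. The error is bounded by seminorms of $q$, locally uniformly in $\zeta$. \hB

\subsubsection{}
Call $h$ $q$-flat if its derivatives of order less than $q$ vanish at $p$. Let $\cT_qh$ be the Taylor polynomial of $h$ of degree less than $q$ in the chart around $p$, multiplied by an $M$-invariant cut-off function. The range of $\cT_q$ is finite-dimensional and $M$-invariant. If $h$ is $q$-flat, then Taylor's formula and (\ref{growth}) give
\begin{equation}\label{flat}
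e^{-i|u|}\,|\nabla^ih(u^{-1}x)|\le c\,e^{-q|u|/2}\,\|h\|_{\max(i,q)}
\end{equation}
for $x$ in a compact subset of $\bar X\setminus\{p\}$.

\begin{prop}\label{pure}
The push-down $\pi^U_*:\cC_\lambda\to\varrho^sC^\infty(\bar X\setminus\{p\},V(\gamma,\vp))$ converges for large $\Ree\lambda$ and has a finitely meromorphic continuation to $\C$. Given a disc in $\C$, the series converges there on $q$-flat sections if $q$ is large.
\end{prop}
\proof
Both statements about convergence follow from Lemma \ref{contr}, (\ref{growth}) and (\ref{flat}). For the continuation we may replace $U$ by the subgroup of Lemma \ref{struct}. Write $h=(1-\cT_q)h+\cT_qh$. The first term contributes a holomorphic family on the disc. It remains to treat $F=\varrho^sh$ for finitely many fixed sections $h$. We can take them to be eigenvectors of $M_U$, acting on $V(\gamma)$ only.

Then $\pi^U_*F(x)$ is a finite sum of series $\sum_H\vartheta(H)p_\vartheta(H)F(\exp(-H)x)$. Let $x=(n,y)$ vary in a compact set, and put $r=|H|$. By (\ref{symbol}) and (\ref{tilt}), for large $r$ the function $y^{-s}p_\vartheta(H)F(\exp(-H)x)$ is $r^{l-2s}$ times a smooth function of $(1/r,\delta'_{1/r}H,x)$ which is entire in $\lambda$. Here $l$ is a fixed integer. Expand this function in powers of $1/r$. Each term of the expansion gives a meromorphic sum by Lemma \ref{epstein}. If the expansion is long enough, the sum of the remainders converges on the disc, with all derivatives in $x$. The singular parts factor through $\cT_q$, so they have finite rank. \hB

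\section{The general case}

\subsection{The transfer operator}

\subsubsection{}
To every $x\in\Lambda$ we attach a set $S_x\subset\Gamma$, a function $\eta_x$, and a neighbourhood $O_x\subset\bar X$ of $x$ such that
\begin{equation}\label{half}
j_g\le\tfrac12\quad\mbox{and}\quad\|dg^{-1}\|\le\tfrac12\qquad\mbox{on }\supp\eta_x\cap gO_x\ ,\quad g\in S_x\ .
\end{equation}
If $x$ is conical, take $\eta_x=1$ and $S_x=\{g_n\}$, with $g_n$ as in \ref{geom} and $n$ large. Lemma \ref{contr} gives (\ref{half}) for small $O_x$. If $x=p$ is parabolic, take $\eta_x=\eta_p$ and $S_x=U_p$. By Lemma \ref{contr} the inequalities hold on $\supp\eta_p$ for all but finitely many $u\in U_p$. Choose $O_p$ such that $uO_p$ misses $\supp\eta_p$ for the exceptions.

Finitely many of the $O_x$ cover $\Lambda$. Choose a smooth partition of unity $1=\kappa_0+\sum_i\kappa_i$ on $\bar X$ such that $\kappa_0$ vanishes near $\Lambda$ and $\supp\kappa_i\subset O_{x_i}$. For conical $x_i$ write $S_{x_i}=\{g_i\}$. For parabolic $x_i$ write $x_i=p_i$ and $U_i=U_{p_i}$. We define
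\begin{align*}
\cL F&=\sum_{con}g_i(\kappa_iF)+\sum_{par}\eta_{p_i}\,\pi^{U_i}_*(\kappa_iF)\ ,\\
\cA F&=\sum_{g\in\Gamma}g(\kappa_0F)+\sum_{par}\ \sum_{g\in\Gamma/U_i}g\big(\chi_{p_i}\,\pi^{U_i}_*(\kappa_iF)\big)\ .
\end{align*}
The sums over $g$ in $\cA$ are locally finite on $\bar X\setminus\Lambda$. By Proposition \ref{pure}, both $\cL:\cC_\lambda\to\cC_\lambda$ and $\cA:\cC_\lambda\to\varrho^sC^\infty(\bar X\setminus\Lambda)$ are finitely meromorphic on $\C$. Since $\sum_{u\in U_p}u\eta_p=1-\chi_p$, we have
\begin{equation}\label{key}
\pi^\Gamma_*\circ(1-\cL)=\cA
\end{equation}
whenever the series involved converge absolutely.

\subsubsection{}
We use the following theorem of Gohberg and Sigal \cite{GS}. Consider a finitely meromorphic family of operators on a Banach space over a connected domain. Assume that its constant Laurent coefficient at every point is Fredholm, and that it is invertible at one point. Then the inverse is finitely meromorphic.

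\begin{prop}\label{fred}
The family $(1-\cL)^{-1}$ on $\cC_\lambda$ is finitely meromorphic on $\C$.
\end{prop}
\proof
For real $s$, Lemma \ref{contr} and (\ref{half}) bound the norm of $\cL$ on $C^0$ by
$$\sum_i\sum_{g\in S_{x_i}}\|\vp(g)\|\min(\tfrac12,ce^{-|g|})^s\ .$$
By (\ref{growth}) this is less than one for some large $s_0=\rho+\lambda_0$. Fix a disc containing $\lambda_0$, and take $q$ large. Write $\cL=\cL'+\cL''$, where $\cL'$ is obtained by replacing each $\pi_*^{U_i}$ by $\pi_*^{U_i}(1-\cT_q)$. For $k>q$ the family $\cL'$ is holomorphic on $C^k$, and $\cL''$ is meromorphic with Laurent coefficients of finite rank.

We estimate $\cL'h$ by Lemma \ref{contr}. The terms containing $\nabla^kh$ are controlled by (\ref{half}). All other terms, including those coming from $\cT_q$, are summable by (\ref{flat}) and (\ref{growth}), with sum $O(\|h\|_{k-1})$. Thus
$$\|\cL'h\|_k\le\epsilon_k\|h\|_k+c_k\|h\|_{k-1}\ ,$$
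$$\epsilon_k=c\sum_i\sum_{g\in S_{x_i}}\|\vp(g)\|\,e^{-\Ree s\,|g|}\min(\tfrac12,ce^{-|g|})^k\ ,$$
with $c$ independent of $k$. By dominated convergence, $\epsilon_k\le\frac12$ on the disc for all large $k$. Then
$$\|h\|_k\le2\|(1-\tau\cL')h\|_k+2c_k\|h\|_{k-1}\ ,\qquad0\le\tau\le1\ .$$
The inclusion $C^k\subset C^{k-1}$ is compact. So $1-\tau\cL'$ has closed range and finite-dimensional kernel. Its index does not depend on $\tau$, hence is zero.

At $\lambda_0$ the operator $1-\cL$ is injective on $C^0$, and therefore invertible on $C^k$. The theorem of Gohberg and Sigal gives a finitely meromorphic inverse on $C^k$ for every large $k$. The inverse on $C^{k+1}$ is the restriction of the inverse on $C^k$. So we obtain a finitely meromorphic inverse on smooth sections. The disc was arbitrary. \hB

\subsection{Push-down}

\subsubsection{}
\begin{prop}\label{push}
We have $\|\vp(g)\|=O(e^{s_0|g|})$ on $\Gamma$. The push-down $\pi^\Gamma_*:\cC_\lambda\to\varrho^sC^\infty(\bar X\setminus\Lambda,V(\gamma,\vp))$ converges for large $\Ree\lambda$. It has the finitely meromorphic continuation $\cA(1-\cL)^{-1}$ to $\C$.
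\end{prop}
\proof
Let $F$ have compact support in $X$. By (\ref{half}), the minimum of $\varrho$ on $\supp\cL F$ is at least twice its minimum on $\supp F$. So $\cL^nF=0$ for large $n$. All sums in (\ref{key}) are locally finite for such $F$, and hence $\pi^\Gamma_*F=\cA\sum_n\cL^nF$. At $s_0$ this gives $|\pi^\Gamma_*F(o)|\le c\sup|\varrho^{-s_0}F|$, with $c$ independent of $F$. Taking for $F$ a small bump at $g^{-1}o$ we obtain the bound for $\vp(g)$.

Convergence for $\Ree s>s_0+2\rho$ now follows from Lemma \ref{contr}. The continuation follows from (\ref{key}) and Proposition \ref{fred}. \hB

\subsubsection{}\label{local}
Let $p\in\Pi$. For each $p_i\in\Gamma p$ choose $g'_i\in\Gamma$ with $g'_ip_i=p$, and put
$$F_p=\sum_{p_i\in\Gamma p}g'_i\big(\kappa_i(1-\cL)^{-1}F\big)\in\cC_\lambda\ .$$
This depends meromorphically on $\lambda$. The formula for $\cA$ shows that
\begin{equation}\label{incusp}
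\pi^\Gamma_*F=\pi_*^{U_p}F_p
\end{equation}
on $C_p$, outside a fixed set which is compact modulo $U_p$. This identity provides the control in the cusps which is needed in Section \ref{spec}.

\subsubsection{}
Every $V(\sigma_{-\lambda})$ is a direct summand of some $V(\gamma_{-\lambda})$, and $b$ is equivariant and has a right inverse independent of $\lambda$. So Propositions \ref{pure} and \ref{push} hold for sections of $V(\sigma_{-\lambda},\vp)$ on $\partial X$. The operators $\cL$, $\cL'$, $\cA$ and the sections $f_p$ are defined on $\partial X$ by the same formulas, and the proof of Proposition \ref{fred} applies without change. All these constructions commute with $b$.

\subsection{Extension, restriction, and the scattering matrix}

\subsubsection{}\label{extU}
Let $U=U_p$, and let $v$ have compact support in $\partial X\setminus\{p\}$. Away from the poles, $ext^Uv$ is $U$-invariant and equals $\sum_uuv$ on $\partial X\setminus\{p\}$. It is determined by this restriction, because $\pi^U_*f$ is $U$-invariant. It follows that
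\begin{equation}\label{resext}
res_p(ext^Uv)=ext^U(\chi_pv)\ .
\end{equation}
It also follows that on $U$-invariant distributions $res_p$ depends only on $\chi_p$, and not on $\eta_p$. Hence $res^\Gamma$ has values in $D_\Gamma(\sigma_\lambda,\vp)$.

Let $\cL^t$ be the transpose of the transfer operator of $(\tilde\sigma_{-\lambda},\tilde\vp)$. Put
$$\cN(\phi,(v_p))=\kappa_0\phi+\sum_{par}\kappa_iv_{p_i}\ .$$
If $v$ is $\Gamma$-invariant, then $\cL^tv=\sum_{con}\kappa_iv+\sum_{par}\kappa_i\,ext^{U_i}(\eta_{p_i}v)$. Therefore
\begin{equation}\label{dual}
(1-\cL^t)v=\cN\,res^\Gamma v\ .
\end{equation}

\subsubsection{}
\begin{lem}\label{conv}
For large $\Ree\lambda$ and $d\in D_\Gamma(\sigma_\lambda,\vp)$ the series (\ref{extsum}) converges absolutely on every test section. Its sum $v$ is $\Gamma$-invariant and satisfies $res^\Gamma v=d$.
\end{lem}
\proof
Fix $p$. At most one coset $U_pg$ satisfies $go\in C_p$. So we can choose representatives of $U_p\backslash\Gamma$ such that the points $go$ lie in a compact subset of $\bar X\setminus\{p\}$. They accumulate only in $\Lambda\setminus\{p\}$, which is disjoint from $\supp v_p$. By Lemma \ref{contr} the sum of the $|\langle v_p,gf\rangle|$ over these representatives converges, in a half-plane which does not depend on $v_p$. The first sum in (\ref{extsum}) converges by Proposition \ref{push}. Invariance and $v_{|\Omega}=\phi$ are clear.

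All terms of (\ref{extsum}) other than $v_p$ have compact support in $\partial X\setminus\{p\}$, and $U_p$ permutes them freely. Apply (\ref{resext}) to each orbit. We have $\chi_pv_{p'}=0$ for $p'\ne p$, and only finitely many orbits of terms $g(\chi_0\phi)$ meet $C_p$. Hence $res_pv-v_p=ext^{U_p}v'$ for some $v'$ of compact support. The left side vanishes on $\partial X\setminus\{p\}$. By \ref{extU} it vanishes identically. \hB

\subsubsection{}
\begin{lem}\label{deform}
For $\lambda_0$ outside a countable set, every $d\in D_\Gamma(\sigma_{\lambda_0},\vp)$ is the value at $\lambda_0$ of a meromorphic family $d_\lambda\in D_\Gamma(\sigma_\lambda,\vp)$ on any sufficiently large disc.
\end{lem}
\proof
Consider one cusp from each orbit, and move it to $\infty$ by an element of $K$. Put $\psi=\varrho/y$ on $\partial X\setminus\{p\}$. Then $j_u=(\psi\circ u^{-1})/\psi$ for $u\in U_p$. By a partition of unity there is a positive function $\Psi$ on $\Omega$ which satisfies $j_g=(\Psi\circ g^{-1})/\Psi$ for $g\in\Gamma$ and equals $\psi$ on $\supp\chi_p$ for the chosen cusps. The distribution $\phi_\lambda=\Psi^{\lambda-\lambda_0}\phi$ is invariant for the parameter $\lambda$. We must extend $\chi_p\phi_\lambda$ across $p$ in a $U_p$-invariant way.

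Let $v_p$ have order $k$, and use the norm $r$ of (\ref{lead}). By (\ref{symbol}), near $p$ the derivatives of order $i$ of $\psi^\zeta$ are $O(r^{2i-2\Ree\zeta})$, and the distance to $p$ is $O(1/r)$. So for large $\Ree\lambda$ the function $\psi^{\lambda-\lambda_0}$ is of class $C^k$, and $\psi^{\lambda-\lambda_0}v_p$ is an invariant extension. Take a disc which contains $\lambda_0$ and such $\lambda$. For large $q$,
$$\langle e_\lambda,h\rangle=\langle v_p,\psi^{\lambda-\lambda_0}(1-\cT_q)h\rangle$$
defines a holomorphic family of extensions on the disc.

Let $W_q$ be the finite-dimensional annihilator of the $q$-flat sections. We look for $w_\lambda\in W_q$ such that $e_\lambda+w_\lambda$ is invariant under finitely many generators $u_l$ of $U_p$. This is the linear system $(u_l-1)w_\lambda=(1-u_l)e_\lambda$. It is solvable for large $\Ree\lambda$. In particular its right side lies in $W_q$ for these $\lambda$, and hence for all $\lambda$ in the disc. Its matrix is entire in $\lambda$ and depends only on $q$ and the cusp. We exclude the countably many $\lambda_0$ at which one of these matrices does not have its generic rank.

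At $\lambda_0$ the system has the solution $v_p-e_{\lambda_0}$. Choose a maximal minor which does not vanish at $\lambda_0$, and keep the free variables of this solution fixed. Cramer's rule gives a meromorphic $w_\lambda$ with the required value at $\lambda_0$. It solves the whole system for large $\Ree\lambda$, and hence on the disc. Finally define the remaining $v_{gp,\lambda}$ by equivariance. \hB

\subsubsection{}
{\it Proof of Theorem \ref{A}.} Define
$$ext^\Gamma=(1-\cL^t)^{-1}\circ\cN\ .$$
This family is finitely meromorphic by Proposition \ref{fred}. By Lemma \ref{conv} and (\ref{dual}) it agrees with the series (\ref{extsum}) for large $\Ree\lambda$. This proves 1.

Away from the poles, (\ref{dual}) says that $ext^\Gamma\circ res^\Gamma$ is the identity on invariant distributions. Conversely, let $d_\lambda$ be a family as in Lemma \ref{deform}, on a disc which meets the half-plane of convergence. The identities $g\,ext^\Gamma d_\lambda=ext^\Gamma d_\lambda$ and $res^\Gamma ext^\Gamma d_\lambda=d_\lambda$ hold in that half-plane, and hence at $\lambda_0$. This proves 2. Assertion 3 follows from 2, since $J_\lambda$ is meromorphic and preserves invariance. \hB

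\subsubsection{}\label{cuspcomp}
Let $p\in\cP^{max}$. An invariant functional $\xi$ on $V_\sigma\otimes V_\vp$ defines the $U_p$-invariant distribution $f\mapsto\xi(f(k_p))$. Its translates, together with $\phi=0$, form a boundary datum for every $\lambda$. Inserting it into the formula for $ext^\Gamma$ shows that $\pi^\Gamma_{*,p}$ is meromorphic, and that
\begin{equation}\label{fp}
\pi^\Gamma_{*,p}f=\pr_pf_p(k_p)\ .
\end{equation}

\subsection{The resolvent}

\subsubsection{}
We now prove Theorem \ref{B}. By Propositions \ref{free} and \ref{push} the formula
\begin{equation}\label{RY}
R_Y(z)\,\pi^\Gamma_*f=\pi^\Gamma_*F_0+\dots+\pi^\Gamma_*F_m
\end{equation}
gives the continuation to $\Sigma$. The function $e^{-s\dist(\cdot,x')}$ is the sum of a compactly supported continuous function and an element of $\cC_\lambda$, both entire in $s$. So Proposition \ref{push} also continues the Poincar\'e series. For trivial $\gamma$ the poles of $R_X$ are simple with residues of finite rank \cite{MW}. It remains to show that $R_Y$ is finitely meromorphic at a point $z_0$ where $R_X$ is.

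\subsubsection{}
Restrict $f$ to a subspace of finite codimension on which $R_X(z)f$ is holomorphic at $z_0$. Write $F_j=\varrho^{s_j(z)}h_j(z)$. The $h_j$ may have poles which cancel in the sum. The push-down is compatible with the inclusions $\cC_{\lambda+1}\subset\cC_\lambda$. After moving integer powers of $\varrho$ into the $h_j$, we can therefore assume that any two of the numbers $s_j(z_0)$ are equal or differ by a non-integer. The functions $s_j$ remain pairwise distinct.

In each group $s_1,\dots,s_l$ with a common value at $z_0$, use Newton's interpolation formula to express the $\varrho^{s_j}$ through the divided differences $[s_1,\dots,s_j]\varrho^s$. We obtain
$$R_X(z)f=F_0+\sum_{\rm groups}\ \sum_j\big([s_1,\dots,s_j]\varrho^s\big)\,\tilde h_j(z)$$
with meromorphic $\tilde h_j$. The divided differences are holomorphic in $z$. Their values at $z_0$ are $\varrho^{s_1(z_0)}(\log\varrho)^{j-1}/(j-1)!$. By uniqueness of asymptotic expansions these are linearly independent over $C^\infty(\bar X)$, modulo sections vanishing to infinite order on $\partial X$. Starting with the most singular one, we conclude that all singular Laurent coefficients of the $\tilde h_j$ vanish to infinite order on $\partial X$.

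The singular parts and $F_0$ thus add up to a family of rapidly decreasing sections. This family is holomorphic at $z_0$, since $R_X(z)f$ is. Its push-down is a convergent series and is holomorphic, too. The rest of (\ref{RY}) consists of divided differences of the family $s\mapsto\pi^\Gamma_*\circ\varrho^s$, applied to holomorphic sections. This family is the sum of a holomorphic one and a polar part with values in a fixed finite-dimensional space. So the singular coefficients of $R_Y$ have finite rank. \hB

\section{The spectral decomposition}\label{spec}

\subsection{Norms of push-downs}

\subsubsection{}
From now on $\vp$ is unitary. Call $\lambda\ne0$ regular if it is not a pole of $(1-\cL)^{-1}$, of $I$, or of any $\pi_*^{U_p}$.

\begin{prop}\label{norm}
Let $F_\lambda\in\cC_\lambda$ be holomorphic near a regular point $\lambda_0$, and put $\ve=\Ree\lambda$.
\begin{enumerate}
\item If $\Ree\lambda_0>0$, then $\pi^\Gamma_*F_\lambda$ is bounded in $L^2(Y)$ for $\lambda$ near $\lambda_0$.
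\item If $\Ree\lambda_0=0$ and $f=bF_{\lambda_0}$, then $\pi^\Gamma_*f\in L^2(B)$. As $\lambda\to\lambda_0$ with $\ve>0$,
$$2\ve\,\|\pi^\Gamma_*F_\lambda\|^2_{L^2(Y)}\longrightarrow\|\pi^\Gamma_*f\|^2_{L^2(B)}+\sum_{p\in\cP^{max}}\vol_p^{-1}\,|I(\lambda_0)\pi^\Gamma_{*,p}f|^2\ .$$
\item Let $F'_{\lambda'}$ be a second family as in 2, with $\lambda'\to\lambda_0'\ne\lambda_0$ and $\Ree\lambda'\asymp\ve$. Then $\ve\,(\pi^\Gamma_*F_\lambda,\pi^\Gamma_*F'_{\lambda'})\to0$.
\end{enumerate}
\end{prop}
\proof
In a boundary chart the product of two sections of $\cC_\lambda$ and $\cC_{\lambda'}$ leads to an integral
$$\int_0^1y^{\lambda+\bar\lambda'}q(y)\,\frac{dy}y=\frac{q(0)}{\lambda+\bar\lambda'}+O(1)$$
with smooth $q$. This proves the local version of all three assertions, in which a cut-off function with compact support in $\Gamma\backslash(\bar X\setminus\Lambda)$ is inserted in the integrals. It proves them for the trivial group as well. By (\ref{incusp}), (\ref{fp}) and a partition of unity, it remains to consider the case $\Gamma=U=U_p$. Here the series converges for $\Ree s>Q/2$ by (\ref{growth}).

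\subsubsection{}
Assume that the cusp has smaller rank, so that $Q<2\rho$. Let $\Xi(g)=\int_{K/M}j_g^\rho$ be Harish-Chandra's spherical function. It satisfies $\Xi(g)=O((1+|g|)e^{-\rho|g|})$ \cite[Ch.~VII]{Kn}. By (\ref{growth}) we have $\sum_{u\in U}\Xi(u)<\infty$. Unfolding gives
$$(\pi^U_*F_\lambda,\pi^U_*F'_{\lambda'})_{L^2(U\backslash X)}=\sum_{u\in U}(uF_\lambda,F'_{\lambda'})_{L^2(X)}\ .$$
For $K$-invariant $F,F'\in L^2(X)$ one has $|(gF,F')|\le\Xi(g)\|F\|\|F'\|$ \cite{CHH}. Since $|F_\lambda|\le c\varrho^{\rho+\ve}$ and $\|\varrho^{\rho+\ve}\|^2=O(1/\ve)$, the term belonging to $u$ is $O(\Xi(u)/\ve)$. This proves 1, and it allows us to pass to the limit term by term. Each term is covered by the case of the trivial group. In 3 all limits vanish. In 2 the limit is $\sum_u(uf,f)_{L^2(\partial X)}$. This equals $\|\pi^U_*f\|^2_{L^2}$ by unfolding, which is justified since $\int|uf||f|=O(\Xi(u))$.

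\subsubsection{}
Assume that the cusp has full rank and that $p=\infty$. Let $\tau$ be the unitary representation of $U$ on $V_\gamma\otimes V_\vp$. Then
$$\pi^U_*F_\lambda(na_y)=\sum_{u\in U}\tau(u)F_\lambda((u^{-1}.n)a_y)\ .$$
For fixed $y\ge1$ this is a section of a flat unitary bundle over the compact manifold $U\backslash N$. By (\ref{lead}) its gradient is at most
$$c\,y^{\rho+\ve}\sum_ur(u^{-1}.n,y)^{-2\rho-2\ve-1}=O(y^{\rho-\ve-1})\ ,$$
uniformly as $\ve\to0$. Its orthogonal projection onto the parallel sections is $\vol_p^{-1}\pr_p\int_NF_\lambda(na_y)\,dn$. The Poincar\'e inequality and (\ref{Nint}) give
$$\pi^U_*F_\lambda(\cdot\,a_y)=\vol_p^{-1}\,y^{\rho-\lambda}I(\lambda)\pr_pbF_\lambda(e)+O(y^{\rho-\ve-1})$$
in $L^2(U\backslash N)$. Integration against $y^{-2\rho-1}dy$ over $[1,\infty)$ gives the three assertions. \hB

By the closed graph theorem, $\pi^\Gamma_*:C^\infty(\partial X)\to L^2(B)$ is continuous at regular imaginary points. This justifies (\ref{adj}).

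\subsection{The continuous part}

\subsubsection{}\label{ac}
Fix $\gamma$, let $f\in C_c^\infty(X,V(\gamma,\vp))$, and put $F=\pi^\Gamma_*f$. By analytic continuation, (\ref{RY}) represents the $L^2$-resolvent on the physical sheet. Remove from $\R$ the points $c_j$ and all $\nu$ such that some term of (\ref{RY}) has a pole at $\nu+i0$, or some $\lambda_j(\nu+i0)$ is not regular. The removed set is closed and discrete, and it does not depend on $f$. On its complement $(R_Y(z)F,F)$ extends continuously to the real axis. So the spectral measure of $F$ is absolutely continuous there. Hence $\Delta$ has no singular continuous spectrum, and its eigenvalues lie in the removed set.

By Stone's formula the density of the spectral measure at $\nu$ is the limit of $\frac{\ve'}\pi\|R_Y(\nu+i\ve')F\|^2$ as $\ve'\downarrow0$. If $c_j<\nu$, put $t_j=\sqrt{\nu-c_j}$. Then $\lambda_j\to-it_j$ and $\ve'/(2\Ree\lambda_j)\to t_j$. We apply Proposition \ref{norm} to (\ref{RY}). The terms with $j=0$ or $c_j>\nu$ stay bounded, and the mixed terms do not contribute.

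Decompose $\gamma_{|M}$ orthogonally by isometries $T\in\Hom_M(V_\sigma,V_\gamma)$ with $\sigma$ irreducible. Put $t=\sqrt{\nu-c_\sigma}$ and $f_T=T^*\hat f(-it)$. By (\ref{bF}) and (\ref{MS}) the density equals
\begin{equation}\label{dens}
\sum_{(\sigma,T),\ c_\sigma<\nu}\frac1{4\pi t}\Big(\mu_\sigma(t)\,\|\pi^\Gamma_*f_T\|^2_{L^2(B)}+\sum_{p\in\cP^{max}}\vol_p^{-1}|\pi^\Gamma_{*,p}f_T|^2\Big)\ .
\end{equation}

\subsubsection{}
By (\ref{adj}) the bracket in (\ref{dens}) is the squared norm of the functional
$$\cB(\sigma_{it},\vp)\ni d\longmapsto(f_T,ext^\Gamma d)=(F,P^T_{it}\,ext^\Gamma d)_{L^2(Y)}\ .$$
Let $\cF_\gamma F(\sigma,T,t)\in\cB(\sigma_{it},\vp)$ be the vector representing it. We have $d\nu=2t\,dt$. So (\ref{dens}) shows that
$$\cF_\gamma:L^2(Y,V_Y(\gamma,\vp))\longrightarrow\bigoplus_{(\sigma,T)}\int^\oplus_{(0,\infty)}\cB(\sigma_{it},\vp)\,\frac{dt}{2\pi}$$
vanishes on eigensections and is isometric on their orthogonal complement. Formula (\ref{dens}) can be integrated over any Borel set. Therefore $\cF_\gamma$ intertwines bounded functions of $\Delta$ with multiplication by the same functions of $c_\sigma+t^2$.

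\begin{lem}
The map $\cF_\gamma$ is surjective.
\end{lem}
\proof
Let $(d_{\sigma,T}(t))$ be orthogonal to the range. The range is invariant under multiplication by bounded functions of $\nu$. Testing with a countable dense set of $F$, we obtain for almost every $\nu$
$$\sum_{(\sigma,T),\ c_\sigma<\nu}P^T_{it_\sigma}\,ext^\Gamma d_{\sigma,T}(t_\sigma)=0\ ,\qquad t_\sigma=\sqrt{\nu-c_\sigma}\ .$$
Fix $0\ne\xi^*\in V_\gamma^*$, and put $f^T(k)=\xi^*\circ\gamma(k)T$. This is a $K$-finite vector in $H^{\tilde\sigma,-it_\sigma}$, and
\begin{equation}\label{PE}
\xi^*\big(P^T_{it_\sigma}v(g)\big)=\langle v,gf^T\rangle\ .
\end{equation}
For fixed $\sigma$ the $f^T$ are linearly independent. For different $\sigma$ the representations are irreducible and inequivalent. By the Jacobson density theorem, $(f^T)_{\sigma,T}$ generates the direct sum of the $(\mathfrak g,K)$-modules. Hence every $ext^\Gamma d_{\sigma,T}(t_\sigma)$ vanishes.

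Finally $ext^\Gamma$ is injective on $\cB(\sigma_{it},\vp)$ for almost all $t$. Indeed, the restriction of $ext^\Gamma(\phi,\xi)$ to $\Omega$ is $\phi$. If $\phi=0$, then $res^\Gamma$ recovers $\xi$ by Theorem \ref{A}. \hB

\subsubsection{}
{\it Proof of Theorem \ref{C}.} By the Peter--Weyl theorem,
$$L^2(\Gamma\backslash G,\vp)=\bigoplus_{\gamma\in\hat K}L^2(Y,V_Y(\gamma,\vp))\otimes V_\gamma^*\ .$$
Let $\xi^*$ run through an orthonormal basis of $V_\gamma^*$. The map $F\mapsto(\dim\gamma)^{1/2}\xi^*\circ F$ is isometric. The vectors $(\dim\gamma/\dim\sigma)^{1/2}f^T$, for all $\gamma$, $\xi^*$ and $T$, form an orthonormal basis of $H^{\tilde\sigma,-it}$. By (\ref{PE}) and Schur orthogonality, the components of $\cF$ in this basis are $(\dim\sigma)^{-1/2}\cF_\gamma$. So $\cF$ is a surjective partial isometry whose kernel is the point spectral subspace of the Casimir operator. It is $G$-equivariant because $E(d,f)$ is equivariant in $f$.

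Every irreducible subrepresentation consists of eigenvectors of the Casimir operator. Conversely, only countably many irreducible unitary representations have a given Casimir eigenvalue, since each of them embeds infinitesimally into a principal series representation \cite{CM}. So the direct integral decomposition of an eigenspace is a direct sum. Thus the kernel of $\cF$ is $L^2_{disc}$. \hB

\subsection{The discrete part}

\subsubsection{}
We prove Theorem \ref{D}. Its first assertion was shown in \ref{ac}. For the others we follow the strategy of \cite{BO00} and relate square integrable forms to invariant distributions on the limit set.

\begin{lem}\label{supp}
Let $\Ree\lambda\ge0$. Let $\iota:C^\infty(\partial X,V(\tilde\sigma_{-\lambda}))\to L^2(\Gamma\backslash G,\vp)$ be continuous and $G$-equivariant. Then the invariant distribution $v$ defined by $\langle v,f\rangle=\iota(f)(e)$ is supported in $\Lambda$.
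\end{lem}
\proof
After conjugation, a given point of $\Omega$ has a neighbourhood $O\subset N$ such that $O\times(0,y_0)$ embeds into $Y$. Take $f$ with compact support in $N$. Its derivatives along $K$ are mapped to $L^2$ as well. The Sobolev inequality on $K$ therefore gives
$$\int_0^{y_0}\|y^{-\rho}\iota(f)(\cdot\,a_y)\|^2_{L^2(O)}\,\frac{dy}y<\infty\ .$$
As $\Ree\lambda\geq0$, the functions $y^{\lambda-\rho}\iota(f)(\cdot\,a_y)$ tend to zero in $L^2(O)$ along a sequence $y\to0$. On the other hand
$$y^{\lambda-\rho}\iota(f)(na_y)=\big\langle v,\,y^{-2\rho}f(\delta_{1/y}(n^{-1}\,\cdot\,))\big\rangle\ .$$
This is a convolution with an approximate identity. As a distribution in $n$ it tends to $v$, contracted with $\int_Nf$. So $v$ vanishes on $O$. \hB

\subsubsection{}
\begin{lem}\label{findim}
For all $\sigma$, $\lambda$ and $k$, the invariant distribution sections of $V(\sigma_\lambda,\vp)$ of order at most $k$ with support in $\Lambda$ form a finite-dimensional space.
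\end{lem}
\proof
Let $v$ be such a distribution. Take $q$ large, and let $h$ be $q$-flat at all $p_i$. Then $\cL'h$ is given by convergent series. By invariance,
$$\langle v,\eta_{p_i}\,u(\kappa_ih)\rangle=\langle v,(u^{-1}\eta_{p_i})\,\kappa_ih\rangle\ .$$
The norm of $u^{-1}$ on $C^k$ grows at most exponentially in $|u|$. By (\ref{flat}) the series $\sum_u(u^{-1}\eta_{p_i})\kappa_ih$ therefore converges in $C^k$ if $q$ is large. Its sum has the same $k$-jet as $\kappa_ih$ at every point of $\Lambda$. A distribution of order $k$ annihilates every $C^k$-section whose $k$-jet vanishes on its support \cite[Theorem 2.3.3]{Ho}. It follows that $\langle v,(1-\cL')h\rangle=0$.

The sections $h$ in question form a subspace of finite codimension in $C^l$, $l>q$. For large $l$ the operator $1-\cL'$ is Fredholm on $C^l$, by the proof of Proposition \ref{fred}. So $v$ annihilates a fixed subspace of finite codimension. \hB

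Let $\pi$ be irreducible, unitary, and not in the discrete series. By the Langlands classification \cite[Ch.~VIII]{Kn} and the Casselman--Wallach theorem \cite[Ch.~11]{Wa}, its space of smooth vectors is a quotient of some $C^\infty(\partial X,V(\tilde\sigma_{-\lambda}))$ with $\Ree\lambda\ge0$. Thus $\Hom_G(\pi,L^2(\Gamma\backslash G,\vp))$ embeds into the invariant distributions. They are supported in $\Lambda$ by Lemma \ref{supp}. By the Sobolev inequality near $e$, their order is bounded in terms of $\pi$. Lemma \ref{findim} now finishes the proof of Theorem \ref{D}, 1.

\subsubsection{}
Let $\Omega\ne\emptyset$. We may assume that $\infty\in\Omega$. Suppose that $H^{\tilde\sigma,-\lambda}$ occurs in $L^2_{disc}$, where $0\ne\lambda\in i\R$. We can apply Lemma \ref{supp} both to the embedding and to its composition with the Knapp--Stein operator. So $v$ and $\hat J_\lambda v$ vanish near $\infty$. The same holds for $Dv$, $D\in\mathcal U(\mathfrak g)$, in place of $v$. Hence $\int_N(Dv)(nw)\,dn=(\hat J_\lambda Dv)(e)=0$. This means that $v$ annihilates the $\mathfrak g$-module generated by the constant sections of $V(\tilde\sigma_{-\lambda},\tilde\vp)$ over $N$.

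This module contains all polynomial sections. Otherwise the quotient of the polynomials by it would have a lowest degree $l\ge1$, and $\naaa$ would annihilate that degree. Comparing Casimir eigenvalues gives $c_{\sigma'}-(\lambda+l)^2=c_\sigma-\lambda^2$ for some $\sigma'$, which is impossible for non-real $\lambda$. Since $v$ has compact support in $N$, we conclude that $v=0$, a contradiction.

An eigenvalue of $\Delta$ on $V_Y(\gamma,\vp)$ comes from an irreducible subrepresentation of $L^2_{disc}$. This embeds into a principal series representation, so the eigenvalue is $c_\sigma-\lambda^2$ with $\sigma\subset\gamma_{|M}$. We have just excluded non-zero imaginary $\lambda$. So the eigenvalues are at most $\max_jc_j$. They are bounded below and discrete, hence finite in number. In particular, only finitely many classes in $L^2_{disc}$ contain a given $K$-type.

\subsubsection{}
Finally let $\pi$ belong to the discrete series, and let $\tau$ be one of its $K$-types. Points of $\hat G$ are closed, the tempered dual is closed, and $\pi$ is isolated in it \cite{Was}. So there is $h\in C^*(G)$ such that $\pi(h)$ is the projection onto the $\tau$-isotypic part, while $h$ vanishes on all other tempered representations and on the finitely many other classes in $L^2_{disc}$ containing $\tau$. Multiply $h$ on both sides by the idempotent of $\tau$. Let $R$ denote the right regular representation. If $\pi$ had finite multiplicity, then $R(h)$ would have finite rank on $L^2(\Gamma\backslash G,\vp)$ by Theorem \ref{C}.

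Choose $f\in C_c^\infty(G)\otimes V_\vp$ with $R(h)f\ne0$ in $L^2(G)\otimes V_\vp$. Choose $g_n\in G$ such that $g_no$ tends to a point of $\Omega$. Let $f_n$ be the sum of the $\Gamma$-translates of $f(g_n^{-1}\,\cdot\,)$. For every compact $C\subset G$ the set $g_nC$ embeds into $\Gamma\backslash G$ for large $n$, and it leaves every compact set. Hence $f_n\to0$ weakly. Approximating $h$ by elements of $C_c(G)$, we see that $\|R(h)f_n\|\to\|R(h)f\|\ne0$. So $R(h)$ is not compact, and $\pi$ has infinite multiplicity. This finishes the proof of Theorem \ref{D}. \hB

\end{document}
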